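\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin=3cm,vmargin=2.4cm]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sh}{short}

\title{Approximation of partition functions by subtraction-free circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a polynomial with positive coefficients is approximated on the whole positive orthant by a small circuit of additions, multiplications and divisions if and only if a small Boolean circuit approximates it at floating point inputs. In particular, the $n\times n$ permanent is within a factor $1\pm\eps$ of a quotient of two monotone circuits of size $\poly(n,1/\eps)$. A recent theorem on tropical circuits for linear optimization is the zero-temperature case of our construction.
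\end{abstract}

\section{Introduction}

A {\it subtraction-free circuit} computes with positive numbers using only addition, multiplication and division. It cannot compare, round or branch. If division is also forbidden the circuit is called {\it monotone}, and many partition functions then need exponentially many gates. Valiant \cite{Val} showed this for perfect matchings of a planar graph, and Jerrum and Snir \cite{JS} for the {\it permanent} and for directed spanning trees. Fomin, Grigoriev and Koshevoy \cite{FGK} found that division brings the cost of directed spanning trees down to a polynomial. How far this saving extends is a basic question about the model.

Small subtraction-free circuits are known for Schur functions \cite{Koe,FGK}, for spanning trees \cite{FGK} and for bases of regular matroids \cite{HKL}. They are built from local moves, such as cluster mutations and star-mesh transformations, and they are exact. One does not expect exact circuits for $\#\mathsf{P}$-hard partition functions, and \cite{HKL} points out that this obstruction appears already for binary matroids. On the other hand, the permanent \cite{JSV} and the basis generating polynomial of any matroid \cite{ALOV} can be {\it approximated} in polynomial time. These algorithms run Markov chains. They branch constantly, and bear no resemblance to the evaluation of a rational function.

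At {\it zero temperature}, the operations $(+,\times,/)$ degenerate to $(\max,+,-)$ and a partition function degenerates to the optimum of a linear objective. The resulting {\it tropical circuits} were constructed for spanning trees in \cite{FGK} and for maximum flows in \cite{HS}. Recently, \cite[Theorem 1.1]{VEF} showed that they exist, with polynomial size, for all integral polytopes over which one can optimize in polynomial time. A version of that result appears below as Corollary \ref{cor:zero}.

\smallskip
The question studied here is which partition functions can be approximated, at {\it positive temperature}, by small subtraction-free circuits. Theorem \ref{thm:main} answers it up to polynomial factors. We state the answer informally now and give full definitions in Section \ref{sec:approx}.

\smallskip
For a polynomial $f$ with positive coefficients, call $\Phi(w)=\log_2 f(2^{w_1},\ldots,2^{w_n})$ its {\it free energy}. Approximating $\Phi$ at points $w$ written in binary is the same as approximating $f$, in relative error, at floating point numbers with long exponents.

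\begin{thm}[Theorem \ref{thm:main} and Corollary \ref{cor:examples}]\label{thm:intro}
The following are equivalent, up to polynomial changes in size and constant factors in $\eps$.
\begin{enumerate}
\item A small Boolean circuit computes $\Phi$ to within $\eps$ on inputs of polynomial bit length.
\item A small subtraction-free circuit computes a function $R$ with
\[
(1-\eps)f(x)\leq R(x)\leq(1+\eps)f(x)\qquad\textrm{for all }x\in(0,\infty)^n.
\]
\end{enumerate}
In particular, such circuits of size $\poly(n,1/\eps)$ exist for the $n\times n$ permanent, and for the basis generating polynomial of every binary matroid on $n$ elements.
\end{thm}

By keeping track of numerators and denominators, a subtraction-free circuit of size $S$ can be written as a quotient of two monotone circuits of size at most $4S$. A single monotone circuit that stays within a constant factor of the permanent has the same Newton polytope, hence the same monomials, and so has exponential size by \cite{JS}. {\bf One division therefore reduces the cost of approximating the permanent from exponential to polynomial.} Remark \ref{rem:new} explains why this does not follow by lifting a tropical circuit.

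For bipartite dimer models with determinantal formulas, including those on surfaces of bounded genus, we also obtain an exact statement. Theorem \ref{thm:exact} writes the partition function as $R_+-R_-$, where $R_\pm$ have small subtraction-free circuits and $R_-/R_+$ is doubly exponentially small everywhere. We do not remove this last subtraction.

\smallskip
\noindent{\it Outline.}
Section \ref{sec:general} treats general partition functions. Theorem \ref{thm:main} is stated and proved in Section \ref{sec:approx}, combined with approximate counting in Section \ref{sec:counting}, and taken to zero temperature in Section \ref{sec:zero}. Section \ref{sec:dimers} proves the exact formula for bipartite dimers. Section \ref{sec:remarks} discusses limitations and further questions.

\smallskip
\noindent{\it Notation.}
Logarithms are to base $2$. For a vector, $|\cdot|$ is the maximum norm and $|\cdot|_1$ is the $\ell^1$ norm. For $a\leq b$ we write $[t]_a^b=\min(b,\max(a,t))$. Each occurrence of $\poly$ denotes a polynomial with absolute constants.

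\section{General partition functions}\label{sec:general}

\subsection{Subtraction-free approximation}\label{sec:approx}

We begin with the three notions needed for the theorem: circuits, free energies and evaluators.

\begin{defn}[Circuits]
A {\it subtraction-free circuit} has inputs $x_1,\ldots,x_n\in(0,\infty)$ and the constant $1$, and binary gates $+,\times,/$. A {\it tropical circuit} has real inputs and the constant $1$, and binary gates $\max,+,-$. The {\it size} of a circuit is its number of gates. For a Boolean circuit we also count input and output bits.
\end{defn}

A tropical circuit computes $\min$, absolute values and $[t]_a^b$ with $O(1)$ gates, and multiplies by a fixed integer $M\geq2$ with $O(\log M)$ gates.

\begin{defn}[Free energy]
For an integer $h\geq1$, a {\it partition function of height $h$} is a polynomial
\[
f(x)=\sum_{a\in A}c_a\,x_1^{a_1}\cdots x_n^{a_n},\qquad \emptyset\neq A\subseteq\{0,1,\ldots,2^h\}^n,\qquad 1\leq c_a\leq2^h.
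\]
For $w\in\RR^n$, its {\it free energy}, {\it ground state energy} and set of {\it ground states} are
\[
\Phi(w)=\log\sum_{a\in A}c_a2^{\ip aw},\qquad T(w)=\max_{a\in A}\ip aw,\qquad F(w)=\{a\in A:\ip aw=T(w)\}.
\]
\end{defn}

\begin{defn}[Evaluators]
An {\it $(L,\eps)$-evaluator} for $f$ is a Boolean circuit which, given $w\in2^{-L}\ZZ^n$ with $|w|\leq2^L$, outputs a binary fraction within $\eps$ of $\Phi(w)$.
\end{defn}

This is essentially a circuit version of Demmel's long exponent model \cite{Dem}.

\begin{thm}\label{thm:main}
There is a polynomial $p$ with the following property. Let $f$ be a partition function of height $h$ in $n$ variables, and let $\eps=2^{-k}$ for an integer $k\geq1$.
\begin{enumerate}
\item If $f$ has an $(L,\eps)$-evaluator of size $s$ with $L\geq p(n+h+k)$, then a subtraction-free circuit of size $\poly(n,h,k,s)$ computes a function $R$ with
\[
|\log R(x)-\log f(x)|\leq8\eps\qquad\textrm{for all }x\in(0,\infty)^n.
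\]
The circuit can be constructed from the evaluator in polynomial time.
\item If a subtraction-free circuit of size $S$ computes $R$ with $|\log R-\log f|\leq\eps$ on $(0,\infty)^n$, then for every $L$ there is an $(L,2\eps)$-evaluator of size $\poly(n,k,L,S)$.
\end{enumerate}
\end{thm}

\begin{rem}\label{rem:new}
A tropical circuit of size $S$ for $T$ can be made subtraction-free by replacing $(\max,+,-)$ with $(+,\times,/)$. This is the geometric lifting of tropical combinatorics \cite{Kir}. It gives $f$ only to within a factor doubly exponential in $S$, and two things are missing. First, $T$ does not see the entropy $\Phi-T$, which depends on bounded fluctuations of $w$ even when $|w|$ is arbitrarily large. Second, the lifting is accurate only at very low temperature, where it yields a huge power of the desired quantity, and the circuit has no gate for roots. We deal with the first point in Step 3 and with the second in Step 4.

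Several ingredients are borrowed. The use of simultaneous Diophantine approximation to simplify an objective is due to Frank and Tardos \cite{FT}. Discarding the long end of a reduced basis is as in \cite{HJLS}. Extracting digits with piecewise linear gates, and shifting the input to avoid transition regions, are familiar from neural networks \cite{BMM,LSYZ}. We claim no priority for the zero-temperature consequence of Steps 1 to 3, for which see \cite{VEF}. We give the construction in full because we need its intermediate data and not only its output.
\end{rem}

We record two estimates before the proof. Put $C=h+n(h+1)$ and $\Gamma=C+k+1$. Since $\sum_ac_a\leq2^C$,
\begin{equation}\label{eq:crude}
T(w)\leq\Phi(w)\leq T(w)+C.
\end{equation}
Let $A(w)=\{a\in A:\ip aw>T(w)-\Gamma\}$. The terms outside $A(w)$ add up to at most $(\eps/2)2^{T(w)}$, so
\begin{equation}\label{eq:tail}
0\leq\Phi(w)-\log\sum_{a\in A'}c_a2^{\ip aw}\leq\eps\qquad\textrm{whenever }A(w)\subseteq A'\subseteq A.
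\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (2) is routine. Follow the logarithm of each gate. Products and quotients become sums and differences, and addition becomes the $1$-Lipschitz map $(u,v)\mapsto\max(u,v)+\log(1+2^{-|u-v|})$. All values are at most $2^{L+S}$ in absolute value. Computing each gate to within $2^{-S}\eps$ takes polynomial time and gives total error at most $\eps$.

The proof of part (1) has four steps. The first three construct a tropical circuit, and the fourth lifts it.

\smallskip
\noindent{\bf Step 1 (reading real numbers).}
Let $\delta>0$ be the value of a gate in a tropical circuit. A {\it $\delta$-signal} is a gate with value $0$ or $\delta$, representing the bit $0$ or $1$. Any Boolean circuit can be run on $\delta$-signals, using $\min$, $\max$ and $\beta\mapsto\delta-\beta$.

Signals can also act on real numbers. Fix a positive integer $K$. If $\beta$ is a $\delta$-signal, then
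\begin{equation}\label{eq:gate}
[r]_{-K\beta}^{K\beta}=\begin{cases}0&\textrm{if }\beta=0,\textrm{ whatever the value of }r,\\ r&\textrm{if }\beta=\delta\textrm{ and }|r|\leq K\delta.\end{cases}
\end{equation}
Suppose that the positive and negative parts of an integer $c$ are given in binary by $\delta$-signals. By \eqref{eq:gate} and doubling we can compute $cr$, provided that $c=0$ or $|r|\leq K\delta$.

Tropical circuits are continuous, so they cannot always convert real numbers into signals. The next lemma makes several attempts and reports which ones can be trusted.

\begin{lemma}\label{lem:read}
For $m,\ell\geq1$ there is a tropical circuit of size $\poly(m,\ell)$ with inputs $\delta>0$ and $t\in\RR^m$ which has, for each $j\in\{0,\ldots,m\}$, an output $g_j\in[0,\delta]$ and a string of further outputs, such that:
\begin{enumerate}
\item $g_j=\delta$ for at least one $j$;
\item if $g_j>0$, then the $j$-th string consists of $\delta$-signals encoding a vector $\tau\in2^{-\ell}\ZZ^m$ with $\big|\tau_i-[t_i/\delta]_{-1}^1\big|\leq2^{-\ell}$ for all $i$.
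\end{enumerate}
\end{lemma}

\begin{proof}
Let $J=m+1$ and $u_{ij}=2^\ell\big([t_i/\delta]_{-1}^1+1\big)+j/J\in[0,2^{\ell+2})$. Starting from $r=u_{ij}$, apply $r\mapsto|r-2^e|$ for $e=\ell+1,\ldots,0$. This preserves $\dist(r,\ZZ)$ and ends in $[0,1]$, where the distance is $\min(r,1-r)$. Set
\[
\gamma_j=\big[4J\min_i\dist(u_{ij},\ZZ)-1\big]_0^1 .
\]
For each $i$, at most one $j$ has $\dist(u_{ij},\ZZ)<1/(2J)$. Hence $\gamma_j=1$ for some $j$.

Starting again from $r=u_{ij}$, for $e=\ell+1,\ldots,0$ put $\beta_e=[4J(r-2^e)]_0^1$ and replace $r$ by $r-2^e\beta_e$. If $\gamma_j>0$ then $\dist(u_{ij},\ZZ)>1/(4J)$, and by induction the $\beta_e$ are exactly the binary digits of $\lfloor u_{ij}\rfloor$. They encode $\tau_i=2^{-\ell}\lfloor u_{ij}\rfloor-1$, which has the required accuracy.

These formulas are positively homogeneous in the $u_{ij}$ and the constant $1$, with integer coefficients. We may therefore apply them to $J\delta u_{ij}=J2^\ell([t_i]_{-\delta}^\delta+\delta)+j\delta$ and $J\delta$, obtaining $J\delta\gamma_j$ and $J\delta\beta_e$. Output $g_j=\min(\delta,J\delta\gamma_j)$ and the values $\min(\delta,J\delta\beta_e)$.
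\end{proof}

\smallskip
\noindent{\bf Step 2 (charts).}
This step concerns only Boolean computations. Let $H=2^h$.

First, the evaluator finds an element of $F(v)$ for any $v\in\ZZ^n$ of bit length $\poly(n,h,k)$, provided $p$ is large enough. Indeed, by \eqref{eq:crude}, evaluating at $(2C+3)v$, dividing by $2C+3$ and rounding gives $T(v)$. Apply this to
\[
v^*=(H+1)^nv+\big(1,H+1,\ldots,(H+1)^{n-1}\big).
\]
The digits in base $H+1$ of $T(v^*)\bmod(H+1)^n$ form an element of $F(v)$.

We use three polynomial-time algorithms.
\begin{itemize}
\item[(L1)] Given a rational subspace $V\subseteq\RR^n$, compute the matrix $B_V$ whose rows are the Hermite normal form basis of $V\cap\ZZ^n$, and from it an integer matrix $E_V$ with $B_VE_V=I$ \cite[Chapter 5]{Sch}. The latter exists because $\ZZ^n/(V\cap\ZZ^n)$ is torsion-free. Both matrices depend only on $V$.
\item[(L2)] Given a lattice in $\ZZ^n$, compute a basis $b_1,b_2,\ldots$ whose Gram--Schmidt vectors satisfy $\|b_i\|_2^2\leq2^{j-1}\|b_j^*\|_2^2$ for $i\leq j$ \cite[(1.7) and (1.26)]{LLL}.
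\item[(L3)] Given $\tau\in\mathbb{Q}^d$ and a rational $\theta\in(0,1)$, compute $u\in\ZZ^d$ and an integer $1\leq q\leq2^{d(d+1)/4}\theta^{-d}$ with $|u-q\tau|\leq\theta$ \cite[(1.39)]{LLL}.
\end{itemize}

Call a subspace {\it short} if it is spanned by integer vectors of Euclidean length at most $2^nnH$. Given a rational subspace $W$, apply (L2) to $W\cap\ZZ^n$ and let $j$ be the last index with $\|b_j^*\|_2\leq nH$, or $j=0$ if there is none. Then $\sh(W):=\operatorname{span}(b_1,\ldots,b_j)$ is short. It contains every $b\in W\cap\ZZ^n$ with $|b|\leq H$, because a lattice vector whose last nonzero coefficient is that of $b_i$ has length at least $\|b_i^*\|_2$.

By (L1), there is an integer $Q=2^{\poly(n,h)}$ bounding the entries of $B_V$ and $E_V$ for all short $V$. Define
\[
K=n^2HQ^2,\qquad\theta=\frac1{64K},\qquad P=2^{n^2}\theta^{-n},\qquad\lambda=2\Gamma P,
\]
and let $\ell$ be the least integer with $2^{-\ell}\leq\min\big(\theta/P,\ \eps/(K^2\lambda)\big)$. All of these numbers, and $2^\ell$, have bit length $\poly(n,h,k)$. Regard exponents as row vectors. For short $V$,
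\begin{equation}\label{eq:coords}
\ip bw=(bE_V)(B_Vw)\quad\textrm{if }b\in V\cap\ZZ^n,\qquad\qquad|bE_V|_1\leq K\quad\textrm{if }|b|\leq\max(H,Q).
\end{equation}

Fix $w\in\RR^n$. A {\it chart} for $w$ is a pair $(v,V)$, with $v\in\ZZ^n$ and $V$ short, such that
\[
A(w)\subseteq F(v)\qquad\textrm{and}\qquad F(v)-F(v)\subseteq V.
\]
Its {\it coordinates} are $y=B_Vw$. Since $F(v)$ contains the ground states of $w$, \eqref{eq:coords} gives
\begin{equation}\label{eq:near}
T(w)-K|y|\leq\ip aw\leq T(w)\qquad\textrm{for all }a\in F(v).
\end{equation}
There are two ways to lower the dimension of a chart.

\smallskip
\noindent{\it Merging.} Let $(v,V)$ and $(\tilde v,\tilde V)$ be charts of dimension at most $d$, with $V\neq\tilde V$. The sets $F(v)$ and $F(\tilde v)$ both contain $A(w)\neq\emptyset$, so $F(v+\tilde v)=F(v)\cap F(\tilde v)$. Thus $\big(v+\tilde v,\sh(V\cap\tilde V)\big)$ is a chart of dimension at most $d-1$.

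\smallskip
\noindent{\it Splitting.} Let $(v,V)$ be a chart with coordinates $y$. Suppose that $\delta\geq\lambda$, that $\delta/16\leq|y|\leq\delta$, and that we know a rational $\tau$ with $|\tau-y/\delta|\leq2^{-\ell}$. By (L3) we find $u$ and $q\leq P$ with
\[
|u-qy/\delta|\leq\theta+P2^{-\ell}\leq2\theta.
\]
In particular $u\neq0$ and $|u|\leq2P$. Put $\nu=E_Vu$. For $b\in F(v)-F(v)$, \eqref{eq:coords} gives
\[
\big|\ip b\nu-(q/\delta)\ip bw\big|\leq2\theta K\leq1/2.
\]
So if the integer $\ip b\nu$ is positive, then $\ip bw\geq\delta/(2q)\geq\Gamma$. It follows that every element of $A(w)$ maximizes $\ip\cdot\nu$ over $F(v)$. The set of these maximizers is $F(v')$, where $v'=(2KP+1)v+\nu$, because $|\ip b\nu|\leq2KP$ for all $b\in A-A$. Hence $\big(v',\sh(V\cap\nu^\perp)\big)$ is a chart. Its dimension is less than $\dim V$, since $B_V\nu=u\neq0$.

\smallskip
In both cases the new chart $(v',V')$ is found in polynomial time and satisfies $F(v')\subseteq F(v)$ and $V'\subseteq V$.

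\smallskip
\noindent{\bf Step 3 (a tropical circuit for the free energy).}
We construct a tropical circuit of size $\poly(n,h,k,s)$ with two outputs $Z$ and $\Psi$ such that
\begin{equation}\label{eq:step3}
0\leq T(w)-Z(w)\leq K\lambda\quad\textrm{and}\quad|\eps\Psi(w)-\Phi(w)|\leq5\eps\qquad\textrm{for all }w\in\RR^n.
\end{equation}
Different attempts in Lemma \ref{lem:read} may lead to different charts. We do not follow them separately, which would take exponential size. Instead, each new attempt inspects all the old charts, merges two of them if their subspaces differ, and splits if they all agree.

The circuit works in rounds. After round $t$ it holds a scale $\delta\geq4\lambda$, a number $z$, and $1+t(n+1)$ {\it records} $(g_j,\beta_j,y_j,m_j)$ with the following properties.
\begin{itemize}
\item[(I1)] We have $0\leq T(w)-z\leq K\delta$. All $g_j$ lie in $[0,\delta]$, and $g_{j_0}=\delta$ for some $j_0$.
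\item[(I2)] If $g_j>0$, then $\beta_j$ is a string of $\delta$-signals encoding a chart $(v,V)$, an exponent $a\in F(v)$, and a bit saying whether the record is {\it marked}. Moreover $y_j=B_Vw$ (padded with zeros to length $n$), $m_j=\ip aw$, and $|y_j|\leq K\delta/4$.
\item[(I3)] If $g_j>0$ and the record is marked, then $|y_j|\leq\lambda$. If $g_j>0$ and it is unmarked, then $\dim V\leq n-t$.
\end{itemize}
Nothing is assumed about $\beta_j,y_j,m_j$ when $g_j=0$. For $t=0$ take one unmarked record, with the chart $(0,\RR^n)$, a fixed $a\in A$, $g=\delta=4\max(\lambda,|w|)$ and $z=\ip aw$.

To begin round $t+1$, compute
\begin{align}
\rho&=\max\Big(\lambda,\ \max_j\min\big(|y_j|,Kg_j\big)\Big),\qquad\delta'=4\rho,\nonumber\\
z'&=\max_j\min\big(m_j,\ z+Kg_j\big),\label{eq:znew}\\
\bar y&=\max_j\min\big(y_j,\ Kg_j-2\rho\big)\qquad\textrm{(coordinatewise)}.\nonumber
\end{align}
By (I2) and $\delta\geq4\lambda$ we have $\delta'\leq K\delta$. We also have
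\begin{equation}\label{eq:strong}
Kg_j>\rho\quad\Longrightarrow\quad|y_j|\leq\rho,
\end{equation}
and this applies to $j_0$. Every term in \eqref{eq:znew} is at most $T(w)$: it is at most $m_j$ if $g_j>0$, and at most $z$ if $g_j=0$. The term $j_0$ equals $m_{j_0}$ by (I1). So by \eqref{eq:near},
\begin{equation}\label{eq:zbound}
T(w)-K\rho\leq z'\leq T(w).
\end{equation}

Now apply Lemma \ref{lem:read} at scale $\delta'$ to the numbers $Kg_j$ and the $n$ coordinates of $\bar y$. Each attempt will produce one new record, so the number of records grows by $n+1$. The first entry of that record is the output $g'$ given by the lemma. With \eqref{eq:zbound}, this proves (I1). For the rest of the round, fix an attempt with $g'>0$.

Call $j$ {\it visible} if the reading of $Kg_j/\delta'$ is at least $1/8$, and {\it strong} if it is at least $1/2$. Readings are accurate to $2^{-\ell}\leq1/64$. Hence every $j$ with $Kg_j\geq\rho$ is visible, every visible $j$ has $g_j>0$, the index $j_0$ is strong, and every strong $j$ has $|y_j|\leq\rho$ by \eqref{eq:strong}. Let $\alpha_j$ be the $\delta'$-signal saying that $j$ is visible. Since $K\delta\geq\delta'$, the entries of $[K\beta_j]_0^{\alpha_j}$ are $\delta'$-signals. They carry the bits of $\beta_j$ if $j$ is visible, and vanish otherwise. A Boolean circuit run on $\delta'$-signals can therefore choose a {\it parent} $i$ and a new chart $(v',V')$ by the first of these rules that applies.
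\begin{itemize}
\item[(a)] If some visible record is marked, take it as the parent, and keep its chart and its mark.
\item[(b)] If the visible records do not all have the same subspace, take a strong parent and merge its chart with a visible chart having a different subspace. The result is unmarked.
\item[(c)] Otherwise take a strong parent, and let $\tau$ be the reading of $\bar y/\delta'$. If $|\tau|\geq1/8$, split the parent's chart using the first $\dim V$ entries of $\tau$, and leave the result unmarked. If $|\tau|<1/8$, keep the parent's chart and mark it.
\end{itemize}

Rule (c) needs justification. Here all visible records have the same subspace, hence the same coordinates $y$, and $|y|\leq\rho$. In the definition of $\bar y$, an invisible $j$ contributes at most $-\rho$, a visible $j$ contributes at most $y$, and $j_0$ contributes exactly $y$. Thus $\bar y=y$. If $|\tau|\geq1/8$, then $|y|\geq\delta'/16$ and splitting at scale $\delta'$ is allowed. If $|\tau|<1/8$, then $|y|<\rho$. This forces $\rho=\lambda$, since otherwise the index attaining $\rho$ would be visible and have $|y_j|\geq\rho$. So $|y|\leq\lambda$, and the mark is justified. Together with Step 2, this proves (I3) for the new record.

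In all cases $|y_i|\leq\rho$, and so $|m_i-z'|\leq K\rho$ by \eqref{eq:near} and \eqref{eq:zbound}. Let $V$ and $a$ be the parent's subspace and exponent. The Boolean circuit finds some $a'\in F(v')$. By \eqref{eq:coords},
\[
B_{V'}w=(B_{V'}E_V)\,y_i,\qquad\ip{a'}w=z'+(m_i-z')+\big((a'-a)E_V\big)\,y_i .
\]
Apart from the term $z'$, these are integer combinations of the entries of all the $y_j$ and the numbers $m_j-z'$, with zero coefficients for $j\neq i$. The Boolean circuit outputs the coefficients, and \eqref{eq:gate} evaluates the combinations exactly. Finally $|B_{V'}w|\leq K\rho=K\delta'/4$. This proves (I2) and completes the round.

We run $n+1$ rounds. Subspaces are encoded by $B_V$, and the bound on $1+|v|$ grows by a factor at most $2KP+2$ per round. So all codes have length $\poly(n,h,k)$, and each round has size $\poly(n,h,k,s)$. By (I3), at the end every record with $g_j>0$ is marked. Define $Z$ by applying \eqref{eq:znew} once more. Now $\rho=\lambda$, so \eqref{eq:zbound} is the first half of \eqref{eq:step3}.

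It remains to recover the entropy. Apply Lemma \ref{lem:read} a last time, at the constant scale $K\lambda$, to all the numbers $Kg_j$, $y_j$ and $m_j-Z$. Consider an attempt with $g'>0$. It selects a record whose reading of $g_j/\lambda$ is at least $1/2$, as $j_0$ is, and obtains its data $(v,V,a)$ as before. For this record $|y|\leq\lambda$ and $|\ip aw-Z|\leq K\lambda$. So the attempt knows binary fractions $\hat y$ and $\hat m$ within $K\lambda2^{-\ell}\leq\eps/K$ of $y$ and of $\ip aw-Z$. Put
\[
\hat w=(\Gamma+2K\lambda)\,v+E_V\hat y .
\]
This vector has bit length $\poly(n,h,k)$, and it can stand in for $w$. Indeed, $|\hat y|\leq2\lambda$, so \eqref{eq:coords} gives $\ip{a-a'}{\hat w}\geq\Gamma$ for $a'\in A\setminus F(v)$. Thus $A(\hat w)\subseteq F(v)$. For $a'\in F(v)$, it gives
\[
\big|\ip{a'-a}{\hat w}-\ip{a'-a}w\big|=\big|\big((a'-a)E_V\big)(\hat y-y)\big|\leq\eps.
\]
Applying \eqref{eq:tail} to $w$ and $\hat w$ with $A'=F(v)$, we get
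\[
\big|\big(\Phi(w)-\ip aw\big)-\big(\Phi(\hat w)-\ip a{\hat w}\big)\big|\leq2\eps.
\]
The attempt runs the evaluator on $\hat w$, adds $\hat m-\ip a{\hat w}$, and rounds to a multiple $\eps I$ of $\eps$. Then $|Z+\eps I-\Phi(w)|\leq5\eps$. By \eqref{eq:crude}, $|I|\leq I_*:=2^k(K\lambda+C)+5$. We turn $I$ into the value of a gate by using \eqref{eq:gate} with $r=1$. Indexing the attempts by $j$, set
\[
\Psi=2^kZ+\max_j\min\big(I_j,\ I_*(2g'_j-1)\big).
\]
An attempt with $g'_j=0$ contributes at most $-I_*$, one with $g'_j>0$ contributes at most $I_j$, and one with $g'_j=K\lambda$ contributes exactly $I_j$. So the maximum lies between two values $I_j$ with $g_j'>0$. This proves \eqref{eq:step3}. All queries to the evaluator had length $\poly(n,h,k)$, independently of $s$, and this fixes the polynomial $p$.

\smallskip
\noindent{\bf Step 4 (lifting, and extracting a root).}
Let $S\geq2$ bound the size of the circuit from Step 3. For a positive integer $\beta$, {\it lift} it by replacing $w_i$ with $x_i^\beta$, the constant $1$ with $2^\beta$, and $(\max,+,-)$ with $(+,\times,/)$. Write $w=\log x$. Since $0\leq\log(2^u+2^v)-\max(u,v)\leq1$, induction shows that the logarithm of the $i$-th lifted gate is within $2^i$ of $\beta$ times the original gate.

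Let $U$ be the lift of $\Psi$ with $\beta=2^S$, let $R_0$ be the lift of $Z$ with $\beta=1$, and let $\kappa=2^{S+k}$. Powers are computed by repeated squaring. By \eqref{eq:crude} and \eqref{eq:step3},
\begin{equation}\label{eq:lifted}
\big|\kappa^{-1}\log U-\log f\big|\leq6\eps,\qquad\big|\log R_0-\log f\big|\leq2^S+K\lambda+C.
\end{equation}
So $U$ is an accurate $\kappa$-th power of $f$, and $R_0$ is within a fixed, very large factor of its $\kappa$-th root. We improve $R_0$ by the subtraction-free update
\begin{equation}\label{eq:root}
R\ \longmapsto\ R\cdot\frac{R^\kappa+cU}{cR^\kappa+U},\qquad\textrm{where }c=2^r\textrm{ and }r\geq\eps.
\end{equation}
In terms of the error $d=\log R-\kappa^{-1}\log U$, this reads
\[
d\longmapsto d-\varphi(d),\qquad\varphi(d)=\log\frac{c\,2^{\kappa d}+1}{2^{\kappa d}+c}.
\]
The function $\varphi$ is odd, and $0\leq\varphi(d)\leq r$ for $d\geq0$. The inequality $\varphi(d)\geq r/2$ is equivalent to $2^{\kappa d}\geq c^{1/2}+1+c^{-1/2}$. It holds for $d\geq r$, because $(\kappa-\frac12)r\geq\kappa\eps/2\geq2$ gives $2^{\kappa d}\geq4c^{1/2}$. Hence one update turns a bound $|d|\leq D$ into $|d|\leq\max(r,D-r/2)$, and two updates turn $|d|\leq2r$ into $|d|\leq r$.

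Let $c_i=(1+\eps)^{2^i}$ and $r_i=\log c_i$, so that $\eps\leq r_0\leq2\eps$ and $r_i=2r_{i-1}$. By \eqref{eq:lifted}, the initial error is at most $2r_N$ for some $N=\poly(n,h,k,s)$. Apply \eqref{eq:root} twice with each of $c_N,c_{N-1},\ldots,c_0$ in turn. This uses $O(N(S+k))$ gates and leaves $|d|\leq2\eps$. With \eqref{eq:lifted}, the theorem follows.
\end{proof}

\subsection{Relation to approximate counting}\label{sec:counting}

A {\it fully polynomial randomized approximation scheme (FPRAS)} takes positive rational weights $x$ and returns $f(x)$ to within a factor $1\pm\eps$, with probability at least $3/4$, in time polynomial in the input length and $1/\eps$. An evaluator must handle exponentially larger exponents. The following lemma closes this gap in our examples.

\begin{lemma}\label{lem:truncate}
Suppose that $w=u_0+\sum_{i=1}^r\lambda_iu_i$, where $\ip\cdot{u_0}$ is constant on $A$, $\lambda_i\geq0$ and $u_i\in\ZZ^n$ for $i\geq1$, and some $a^*$ lies in all of $F(u_1),\ldots,F(u_r)$. Let $w'=\sum_{i=1}^r\min(\lambda_i,\Gamma)u_i$. Then
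\[
\big|\big(\Phi(w)-\ip{a^*}w\big)-\big(\Phi(w')-\ip{a^*}{w'}\big)\big|\leq\eps.
\]
\end{lemma}

\begin{proof}
For $a\in A$, each $\ip{a^*-a}{u_i}$ is a nonnegative integer. So $\ip{a^*-a}w$ and $\ip{a^*-a}{w'}$ are either equal or both at least $\Gamma$. Apply \eqref{eq:tail} to $w$ and $w'$, with $A'$ the set of $a$ for which they are equal.
\end{proof}

For a graph $G$ having a perfect matching, the {\it dimer partition function} is $Z_G(x)=\sum_M\prod_{e\in M}x_e$, summed over perfect matchings $M$. The {\it basis generating polynomial} of a matroid is the same sum taken over its bases.

\begin{cor}\label{cor:examples}
Let $0<\eps\leq1/2$. In each case below, a subtraction-free circuit of the stated size computes a function $R$ with $(1-\eps)f\leq R\leq(1+\eps)f$ on the whole positive orthant.
\begin{enumerate}
\item $f$ is the $n\times n$ permanent. The size is $\poly(n,1/\eps)$.
\item $f$ is the basis generating polynomial of a matroid on $n$ elements whose independent sets are recognized by a Boolean circuit of size $s$. The size is $\poly(n,s,1/\eps)$.
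\item $f=Z_G$, where $G$ has $n$ edges and embeds in an orientable surface of genus $g$. The size is $\poly(n,4^g,\log(1/\eps))$.
\end{enumerate}
\end{cor}

\begin{proof}
All three have height $1$. Shrinking $\eps$ by a constant factor, it suffices by Theorem \ref{thm:main} to build evaluators with error $O(\eps)$.

Given $w$, a decomposition as in Lemma \ref{lem:truncate} can be found in polynomial time. For a matroid, order the elements so that $w_1\geq\cdots\geq w_n$, and take
\[
u_0=w_n\mathbf 1,\qquad u_i=\mathbf 1_{\{1,\ldots,i\}},\qquad\lambda_i=w_i-w_{i+1}\quad(1\leq i<n).
\]
The greedy basis serves as $a^*$. For perfect matchings, which include case (1), Edmonds' algorithm \cite{Edm} finds an optimal perfect matching $M$ and an optimal dual solution
\[
w_e=\sum_{v\in e}y_v+\sum_{O\supseteq e}z_O-s_e,\qquad z_O\geq0,\quad s_e\geq0.
\]
Here $O$ runs over polynomially many odd sets of vertices, each containing exactly $(|O|-1)/2$ edges of $M$, and $s_e=0$ on $M$. Let $u_0$ be the first sum. For the $u_i$, take the indicators of the edges inside each $O$, and the vectors $-\mathbf 1_e$ with $e\notin M$.

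In both cases $|w'|\leq\poly(n,\log(1/\eps))$. So we can compute rational weights of polynomial length within a factor $2^{\eps/n}$ of the $2^{w'_i}$. Since $f$ has degree at most $n$, this changes $\log f$ by at most $\eps$. It remains to approximate $f$ at these weights.

In case (1) we use the FPRAS of \cite{JSV}. In case (2), the basis exchange walk for a weighted matroid mixes in polynomial time \cite{ALOV}, which gives an FPRAS by the reduction of counting to sampling \cite{JVV}. In case (3) we compute exactly, since $2^gZ_G$ is a signed sum of $4^g$ Pfaffians of signed adjacency matrices \cite{GL,Tes}.

Finally we fix the random bits, as in \cite{Adl}. An evaluator has only $2^{\poly(n,L)}$ possible inputs. By a union bound, the median of $\poly(n,L)$ independent runs is, with high probability, accurate on all of them at once.
\end{proof}

The proof of case (1) applies to any family of graphs with an FPRAS for $Z_G$. Note that it produces the circuit by a randomized algorithm, so it does not derandomize \cite{JSV}. Once the random bits are drawn, the same rational function serves for every positive real matrix.

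\subsection{Zero-temperature limit}\label{sec:zero}

The output $Z$ of Step 3 uses the evaluator only to find elements of $F(v)$. Scaling away the constant input gives the following statement, which is the known zero-temperature result (see \cite[Theorem 1.1]{VEF} and the related work discussed there).

\begin{cor}\label{cor:zero}
Let $\emptyset\neq A\subseteq\{0,\ldots,2^h\}^n$. Suppose that a Boolean circuit of size $s$ returns an element of $F(v)$ for every $v\in\ZZ^n$ with $|v|\leq2^{p(n+h+1)}$. Then a tropical circuit of size $\poly(n,h,s)$ computes $T(w)$ for all $w\in\RR^n$.
\end{cor}

\begin{proof}
Take all $c_a=1$ and $k=1$. Let $Z(w,c)$ be the output $Z$ when the constant input is replaced by $c$. It is continuous and positively homogeneous in $(w,c)$. By \eqref{eq:step3}, $|Z(w,c)-T(w)|\leq cK\lambda$ for $c>0$. Hence $Z(w,0)=T(w)$.
\end{proof}

\section{Bipartite dimer models}\label{sec:dimers}

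A determinantal formula for $Z_G$ can lose arbitrarily many digits to cancellation when the weights are spread out. In this section we use the circuit for the permanent to rescale the weights, and then push all cancellation into one negligible term.

\begin{defn}[Signed circuits]
A polynomial has a {\it signed circuit of cost $s$} if a positive integer multiple of it is computed from the variables and the constant $1$ by at most $s$ gates $+,-,\times$, and if this circuit, with each $-$ replaced by $+$, takes a value at most $2^s$ at $(1,\ldots,1)$.
\end{defn}

\begin{thm}\label{thm:exact}
Let $G$ be a simple bipartite graph with $m\geq2$ vertices on each side and at least one perfect matching. Suppose that $Z_G$ has a signed circuit of cost $s$. Then for every $k\geq1$, a subtraction-free circuit of size $\poly(m,s)+O(k)$ computes functions $R_+$ and $R_-$ such that
\[
Z_G=R_+-R_-\qquad\textrm{and}\qquad R_-\leq2^{-2^k}R_+
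\]
on the whole positive orthant.
\end{thm}

\begin{proof}
\noindent{\bf Step 1 (rescaling).}
Let $\Theta=1+\sum_e(x_e+1/x_e)$. Form the $m\times m$ matrix $X$ with entries $x_e$ on edges and $\Theta^{-2m}$ on non-edges. A permutation using a non-edge has weight less than $\Theta^{-m}$, while a perfect matching of $G$ has weight at least $\Theta^{-m}$. So a heaviest permutation $\sigma$ is a perfect matching of $G$.

Let $\pi_v$ be the largest weight of a bijection from the first $m-1$ rows to the columns other than $v$. We claim that
\begin{equation}\label{eq:dual}
X_{uv}\pi_v\leq X_{u\sigma(u)}\pi_{\sigma(u)}\qquad\textrm{for all }u,v.
\end{equation}
For $u=m$ this is the optimality of $\sigma$. For $u<m$, form a multigraph from a bijection attaining $\pi_v$, the edge $(u,v)$, and the edges $(i,\sigma(i))$ with $i\notin\{u,m\}$. Its weight is $\pi_vX_{uv}\pi_{\sigma(m)}/X_{u\sigma(u)}$. The first $m-1$ rows have degree two, and so do all columns except $\sigma(u)$ and $\sigma(m)$, which have degree one. A bipartite multigraph of maximum degree two splits into two matchings. Here each covers the first $m-1$ rows, one missing column $\sigma(u)$ and the other missing column $\sigma(m)$. So the weight is at most $\pi_{\sigma(u)}\pi_{\sigma(m)}$, which proves \eqref{eq:dual}.

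Apply Corollary \ref{cor:examples}(1), with $\eps=1/2$, to $X$ with row $m$ and column $v$ removed. This gives subtraction-free functions $c_v$ with $\frac12\pi_v\leq c_v\leq\frac32(m-1)!\,\pi_v$. Put
\[
r_u=\sum_vX_{uv}c_v,\qquad y_{uv}=X_{uv}c_v/r_u .
\]
Then $y_{uv}\leq1$, and \eqref{eq:dual} gives $y_{u\sigma(u)}\geq1/(3\cdot m!)$. Since every perfect matching covers each vertex once,
\begin{equation}\label{eq:gauge}
Z_G(x)=Z_G(y)\,\frac{\prod_ur_u}{\prod_vc_v},\qquad\textrm{and also}\qquad Z_G(y)\geq(3\cdot m!)^{-m}.
\end{equation}
The identity is exact, although the $c_v$ are only approximations.

\smallskip
\noindent{\bf Step 2 (shrinking the negative part).}
Let the signed circuit compute $DZ_G$, so that $1\leq D\leq2^s$. Run it on $y$, keeping each gate as a formal difference of two monotone expressions, and add $1$ to both parts of the output. With $O(s)$ gates this gives
\[
DZ_G(y)=P_+-P_-,\qquad1\leq P_\pm\leq2^{s+1}.
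\]
By \eqref{eq:gauge}, $P_-/P_+\leq1-\eta$, where $\eta=2^{-s-1}(3\cdot m!)^{-m}$. The subtraction-free map
\[
(P_+,P_-)\longmapsto\Big(\frac{P_+^2}{P_++P_-},\ \frac{P_-^2}{P_++P_-}\Big)
\]
preserves the difference and squares the ratio. After $k+\lceil\log(1/\eta)\rceil$ applications, the ratio is at most $e^{-2^k}$. Multiplying both parts by $\prod_ur_u/(D\prod_vc_v)$ gives $R_\pm$.
\end{proof}

\begin{cor}
For bipartite graphs embedded in an orientable surface of genus $g$, Theorem \ref{thm:exact} holds with size $\poly(m,4^g)+O(k)$.
\end{cor}

\begin{proof}
For a bipartite graph, the $4^g$ Pfaffians of \cite{GL,Tes} are determinants up to sign. The determinant has a signed circuit of polynomial cost, since it is an entry of a product of polynomially many matrices of polynomial size whose entries are $0$, $\pm1$ or signed variables \cite{MV}.
\end{proof}

\section{Some remarks}\label{sec:remarks}

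\subsection{Hard partition functions}
The dependence on $\eps$ in Corollary \ref{cor:examples}(1) cannot be improved to $\poly(n,\log(1/\eps))$ unless $\#\mathsf P$ has Boolean circuits of polynomial size. This follows from Theorem \ref{thm:main}(2), since exponentially small relative error determines the permanent of a $0/1$ matrix. Likewise, small circuits approximating the Hamiltonian cycle polynomial would give $\mathsf{NP}\subseteq\mathsf P/\mathrm{poly}$. In the other direction, by Theorem \ref{thm:main}(1), any superpolynomial lower bound on subtraction-free approximation of a partition function of polynomial height gives a superpolynomial lower bound on Boolean circuits.

\subsection{The last subtraction}
Problem 1.1 of \cite{FGK} includes the question of when subtraction can be removed from an exact computation at polynomial cost. Our results do not settle it for dimer models. Theorem \ref{thm:exact} does show that a negative answer for bipartite graphs of bounded genus would have to distinguish $Z_G$ from a function agreeing with it to doubly exponential relative precision. We also do not know whether that theorem holds for non-bipartite graphs. There, rescaling at the vertices is not enough, because of the odd sets in Edmonds' dual.

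\subsection{Degree}
Our circuits use repeated squaring, and their numerators and denominators may have exponential degree. Can the permanent be approximated to within a constant factor by a quotient of two monotone circuits of polynomial size and polynomial degree?

\begin{thebibliography}{ALOV24}

\bibitem[Adl78]{Adl} L.~Adleman. Two theorems on random polynomial time. In {\it Proc. 19th FOCS}, 75--83, 1978.

\bibitem[ALOV24]{ALOV} N.~Anari, K.~Liu, S.~Oveis Gharan and C.~Vinzant. Log-concave polynomials II: High-dimensional walks and an FPRAS for counting bases of a matroid. {\it Ann. of Math.}, 199:259--299, 2024.

\bibitem[BMM98]{BMM} P.~Bartlett, V.~Maiorov and R.~Meir. Almost linear VC-dimension bounds for piecewise polynomial networks. {\it Neural Comput.}, 10:2159--2173, 1998.

\bibitem[Dem02]{Dem} J.~Demmel. The complexity of accurate floating point computation. In {\it Proc. ICM Beijing}, 2002. arXiv:math/0305004.

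\bibitem[Edm65]{Edm} J.~Edmonds. Maximum matching and a polyhedron with $0,1$-vertices. {\it J. Res. Nat. Bur. Standards}, 69B:125--130, 1965.

\bibitem[FGK16]{FGK} S.~Fomin, D.~Grigoriev and G.~Koshevoy. Subtraction-free complexity, cluster transformations, and spanning trees. {\it Found. Comput. Math.}, 16:1--31, 2016.

\bibitem[FT87]{FT} A.~Frank and \'E.~Tardos. An application of simultaneous Diophantine approximation in combinatorial optimization. {\it Combinatorica}, 7:49--65, 1987.

\bibitem[GL99]{GL} A.~Galluccio and M.~Loebl. On the theory of Pfaffian orientations I. Perfect matchings and permanents. {\it Electron. J. Combin.}, 6:R6, 1999.

\bibitem[HJLS89]{HJLS} J.~H\aa stad, B.~Just, J.~Lagarias and C.~Schnorr. Polynomial time algorithms for finding integer relations among real numbers. {\it SIAM J. Comput.}, 18:859--881, 1989.

\bibitem[HKL25]{HKL} C.~Hertrich, S.~Kober and G.~Loho. Arithmetic circuits and neural networks for regular matroids. arXiv:2511.02406, 2025.

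\bibitem[HS23]{HS} C.~Hertrich and L.~Sering. ReLU neural networks of polynomial size for exact maximum flow computation. In {\it Proc. 24th IPCO}, 2023.

\bibitem[JS82]{JS} M.~Jerrum and M.~Snir. Some exact complexity results for straight-line computations over semirings. {\it J. ACM}, 29:874--897, 1982.

\bibitem[JSV04]{JSV} M.~Jerrum, A.~Sinclair and E.~Vigoda. A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries. {\it J. ACM}, 51:671--697, 2004.

\bibitem[JVV86]{JVV} M.~Jerrum, L.~Valiant and V.~Vazirani. Random generation of combinatorial structures from a uniform distribution. {\it Theoret. Comput. Sci.}, 43:169--188, 1986.

\bibitem[Kir01]{Kir} A.~N.~Kirillov. Introduction to tropical combinatorics. In {\it Physics and Combinatorics 2000}, 82--150. World Scientific, 2001.

\bibitem[Koe07]{Koe} P.~Koev. Accurate computations with totally nonnegative matrices. {\it SIAM J. Matrix Anal. Appl.}, 29:731--751, 2007.

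\bibitem[LLL82]{LLL} A.~K.~Lenstra, H.~W.~Lenstra and L.~Lov\'asz. Factoring polynomials with rational coefficients. {\it Math. Ann.}, 261:515--534, 1982.

\bibitem[LSYZ21]{LSYZ} J.~Lu, Z.~Shen, H.~Yang and S.~Zhang. Deep network approximation for smooth functions. {\it SIAM J. Math. Anal.}, 53:5465--5506, 2021.

\bibitem[MV97]{MV} M.~Mahajan and V.~Vinay. Determinant: combinatorics, algorithms, and complexity. {\it Chicago J. Theoret. Comput. Sci.}, Article 5, 1997.

\bibitem[Sch86]{Sch} A.~Schrijver. {\it Theory of Linear and Integer Programming}. Wiley, 1986.

\bibitem[Tes00]{Tes} G.~Tesler. Matchings in graphs on non-orientable surfaces. {\it J. Combin. Theory Ser. B}, 78:198--231, 2000.

\bibitem[Val80]{Val} L.~Valiant. Negation can be exponentially powerful. {\it Theoret. Comput. Sci.}, 12:303--314, 1980.

\bibitem[VEF26]{VEF} {\it Virtual extended formulations from efficient optimization}. Preprint, arXiv:2612.21167, 2026.

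\end{thebibliography}

\end{document}
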